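# An Atiyah–Patodi–Singer theorem for manifolds with corners without invertibility conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Dirac operator on a manifold with corners is usually not Fredholm on $L^2$, and corner anomalies can prevent every smoothing perturbation from being Fredholm. We show that the unperturbed operator is Fredholm between logarithmically weighted spaces, and we compute its index. The formula contains the eta invariant of a self-adjoint operator on the dual complex of faces. The result holds for all product-type Dirac operators up to codimension three, and in every codimension under a non-resonance condition. An arbitrarily small perturbation always achieves that condition.

## 1. Introduction

### 1.1 Setting

Let $X$ be a compact manifold with embedded corners and boundary hypersurfaces $H_1,\dots,H_N$. Its *depth* is the largest codimension of a face. Attaching half-cylinders and orthants gives a complete manifold $M$ with cylindrical coordinates $t_1,\dots,t_N\ge0$, extended by zero. For $I\subset\{1,\dots,N\}$,
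$$\{t_i>0\text{ for all }i\in I\}=M_I\times(0,\infty)^I,$$
where $M_I$ is the completion of $\bigcap_{i\in I}H_i$. It may be empty or disconnected.

Let $D$ be a self-adjoint Dirac-type operator on $M$ of *product type*. This means that on each of these sets the metric and bundle are products and
$$D=\sum_{i\in I}c_i\partial_i+D_I.\tag{1}$$
The $c_i$ are anticommuting unitaries with $c_i^2=-1$, and they anticommute with the operator $D_I$ on $M_I$. Except in Theorem B, we also allow $D$ to contain a bounded self-adjoint term, possibly nonlocal, that commutes with the $t_i$ and respects (1).

Put $r=|t|$ and $\langle r\rangle=(1+r^2)^{1/2}$. Since $e^{-t_i}$ is a boundary defining function, powers of $r$ are logarithmic weights in the $b$-calculus. For $a\in\mathbb R$ set
$$Y_a=\langle r\rangle^{a-1/2}L^2,\qquad W_a=\{u\in\langle r\rangle^{a+1/2}L^2: Du\in Y_a\}.$$
Write $D_a:W_a\to Y_a$ for the induced operator and $\mathcal N_a$ for its kernel. Put
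$$K(D)=\bigcap_{a>-1/2}\mathcal N_a,\qquad K_I=K(D_I).$$
Call $D$ *nonresonant* if $K(D)\subset L^2$. Our hypothesis is:

**(NR)** $D_I$ is nonresonant whenever $|I|\ge2$.

**This is automatic in depth at most three.** In that case these $M_I$ have at most cylindrical ends. A polynomially bounded solution on a cylinder is a constant plus an exponentially decaying term, and for elements of $K_I$ the constant is zero.

### 1.2 Previous results

Depth one is the theorem of Atiyah, Patodi and Singer [APS]. Its extension to corners is recorded as an open problem in [MP, §5.3]. The best results known to me are the following.

* In depth two, Müller [Mü] proved an $L^2$-index theorem under nondegeneracy conditions. Hassell, Mazzeo and Melrose [HMM] proved a signature formula. Loya and Melrose treated perturbed operators when the corner indices vanish (see [Lo]). Salomonsen [Sa] treated a different problem, obtained by attaching wedges.
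* In any depth, Bunke [Bu] proved an index theorem after perturbing the face operators to invertible ones.
* Such perturbations are obstructed [Bu, MN, CL1, CLV]. Carrillo Rouse and Lescure [CL2] computed these *Fredholm anomalies* up to depth three, and Thiry [Th] studied families. When the anomaly is nonzero, there is no Fredholm smoothing perturbation whose index could be computed.
* Kottke and Rochon [KR] proved weighted Fredholm theorems for quasi-fibered boundary metrics, under hypotheses that exclude certain indicial roots of the model operators.

Below, the face operators may have arbitrary kernels and indices, and no indicial root is excluded.

### 1.3 New results

Let $\Delta_I$ be the part of the unit sphere in $(0,\infty)^I$. These simplices form the dual complex of $X$.

**Theorem A.** *Assume that $X$ has depth at most three, or more generally that (NR) holds. Then the $K_I$ are finite dimensional. There is a canonical self-adjoint operator $A$ with compact resolvent on*
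$$\mathcal L=\bigoplus_{I\ne\emptyset}L^2(\Delta_I;K_I)$$
*with the following properties.*

1. *$D_a$ is Fredholm if and only if $a\notin\operatorname{spec}A$. In particular, $\ker_{L^2}D$ and every $\mathcal N_a$ are finite dimensional.*
2. *Suppose $D$ is odd for a product-type grading. Then $A=A^+\oplus A^-$. For $a\notin\operatorname{spec}A$, the limit*
$$\eta_a(A^+)=\lim_{\beta\downarrow0}\sum_{\lambda\in\operatorname{spec}A^+}\operatorname{sgn}(\lambda-a)\,e^{-\beta|\lambda|}$$
*exists (eigenvalues are counted with multiplicity), and*
$$\lim_{s\to\infty}\operatorname{Str}e^{-sD^2}=\operatorname{ind}D_a^++\tfrac12\eta_a(A^+).\tag{2}$$
*Here $\operatorname{Str}$ is the limit of the supertraces over an exhaustion of $M$.*

Let $D_i^\partial$ be the restriction of $c_iD_i$ to even sections.

**Theorem B.** *Assume in addition that $X$ is oriented and even dimensional, and that $D$ is the Dirac operator of a graded Clifford module with a product-type Clifford connection. For $a\notin\operatorname{spec}A$,*
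$$\boxed{\ \operatorname{ind}D_a^+=\int_X\mathrm{AS}(D)-\tfrac12\eta_\partial-\tfrac12\eta_a(A^+)\ }$$
*where $\mathrm{AS}(D)$ is the Atiyah–Singer form and*
$$\eta_\partial=\int_0^\infty\sum_i\int_{M_i}\operatorname{tr}\big(D_i^\partial e^{-s(D_i^\partial)^2}\big)(y,y)\,dy\,\frac{ds}{\sqrt{\pi s}}.$$
*The inner integrals converge absolutely. The outer one converges as an improper integral.*

In depth one, $A=0$, and for $a<0$ this is the formula of [APS]. In §8.3 we compute $\eta_a(A^+)$ in depth two from a finite scattering matrix.

**Theorem C.** *In any depth, every $D$ has self-adjoint perturbations of arbitrarily small norm that satisfy (NR), after a translation of the $t_i$. They are odd if $D$ is odd. They are sums of cutoffs in $(t_i)_{i\in I}$ tensored with finite-rank operators on $M_I$, for $|I|\ge2$.*

Thus no Fredholm anomaly survives on the weighted spaces. I do not know whether (NR) can be dropped from Theorems A and B for unperturbed operators in depth four or more. Non-product metrics are not treated.

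The proof shows, by induction over the faces, that $D$ is approximated at large scales by a dilation-invariant operator on a union of orthants. It borrows cone analysis from [Ch, BS], weights from [LM], quasi-unitary equivalence from [Po], and a trace identity of Callias type [Ca].

## 2. Preliminaries

The constants $C$ and $\epsilon>0$ may change from line to line and are independent of all scales. Write
$$B_\rho=\{|t|_\infty\le\rho\},\qquad \Omega_\rho=B_{2\rho}\setminus B_\rho.$$
A set as a subscript on a norm indicates the $L^2$ norm over that set. Fix a smooth $0\le\chi\le1$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
$$\chi_\rho=\prod_i\chi(t_i/\rho),\qquad \psi_{i,\rho}=(1-\chi(t_i/\rho))\prod_{j<i}\chi(t_j/\rho).$$
Then $1-\chi_\rho=\sum_i\psi_{i,\rho}$, and $\psi_{i,\rho}$ is supported in $\{t_i\ge\rho\}$.

Both $D$ and its models will be *systems* in the following sense. A system is a self-adjoint operator $P$ on a Hilbert space $H$ carrying commuting operators $t_i\ge0$, with $1_{t_i>0}H=L^2((0,\infty);H_i)$ and Clifford generators $c_i$ as in (1), extended by zero. We require:

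* **(P1)** Smooth bounded functions $\phi(t)$ with bounded gradient preserve $\operatorname{dom}P$, and $[P,\phi]=c(d\phi):=\sum_i(\partial_i\phi)c_i$.
* **(P2)** On vectors supported in $\{t_i\ge\delta\}$ with $\delta>0$, $P$ agrees, domain included, with a product operator $c_i\partial_i+P_i$ on $L^2(\mathbb R;H_i)$. Here $P_i$ is a system that anticommutes with $c_i$.

The Fourier transform shows that the product operator is self-adjoint and that
$$\|(c_i\partial_i+P_i)v\|^2=\|\partial_iv\|^2+\|P_iv\|^2.\tag{3}$$
By (P1), $\|e^\phi e^{\mathrm isP}e^{-\phi}\|\le e^{|s|\sup|\nabla\phi|}$. Hence $e^{\mathrm isP}$ has propagation speed at most one in $t$.

Write $\|v\|_R=\|v\|+R\|Pv\|$. Say that $P$ has **property (W)** if, for some $p<\infty$, the operators $1_Q(RP+\mathrm i)^{-1}$ are bounded in the Schatten class $\mathcal S_p$, uniformly over $R\ge1$ and coordinate cubes $Q$ of side $R$.

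**Lemma 1.**

(a) *If $P_i$ has (W), so does $c_i\partial_i+P_i$.*

(b) *Suppose all $P_i$ have (W). Suppose also that, for $0<\theta<\frac12$, the operator $\chi_{\theta R}(RP+\mathrm i)^{-1}$ is a sum of one of norm $O(\theta^\epsilon)$ and one of $\mathcal S_p$-norm $O(\theta^{-1})$. Then $P$ has (W).*

(c) *Suppose $P$ has (W). For each $q>0$, the $\mathcal S_q$ quasi-norm of $1_Qf(RP)$ is uniformly bounded by a Schwartz seminorm of $f$. If moreover $P$ is odd, $f$ is even and $|\phi(t)|\le1$, then for every $k$*
$$|\operatorname{Str}(\phi1_Qf(RP))|\le C_k(f)\,(1+\operatorname{dist}(Q,0)/R)^{-k},\tag{4}$$
*where $C_k$ is a Schwartz seminorm. The left side vanishes if $\operatorname{supp}\hat f\subset[-\tau,\tau]$ and $Q\subset\{t_i>\tau R\}$ for some $i$.*

*Proof.* (a) We have
$$(1+R^2\xi^2+R^2P_i^2)^{-1/2}\le(1+R^2\xi^2)^{-1/4}(1+R^2P_i^2)^{-1/4}.$$
After localization to $Q$, the right side is a tensor product of operators that are uniformly bounded in a Schatten class.

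(b) By (a), $1_Q\psi_{i,\theta R}(RP+\mathrm i)^{-1}$ has $\mathcal S_p$-norm $O(\theta^{-1})$ for large $p$. So the $n$-th singular value of $1_Q(RP+\mathrm i)^{-1}$ is $O(\theta^\epsilon+\theta^{-1}n^{-1/p})$. Take $\theta=n^{-1/(2p)}$.

(c) Let $Z=(RP+\mathrm i)^{-1}$, and let $\zeta=\zeta\tilde\zeta$ be cutoffs at scale $R$. The identity
$$\zeta Z^m=\tilde\zeta Z\big(\zeta+Rc(d\zeta)Z\big)Z^{m-1}$$
and Hölder's inequality give, by induction, a uniform bound for $\zeta Z^m$ in $\mathcal S_{p/m}$. This proves the first claim.

Under the support conditions, finite propagation lets us replace $P$ by the product operator. The odd unitary $c_i$ commutes with its square and with $\phi1_Q$, so the supertrace vanishes. For (4), split $\hat f$ at frequency comparable to $\operatorname{dist}(Q,0)/R$ and apply the first claim to the tail. ∎

Consequently $\operatorname{Str}f(RP):=\lim_{\rho\to\infty}\operatorname{Str}(\chi_\rho f(RP))$ exists. For $R\ge1$ these functionals are equicontinuous on even Schwartz functions.

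## 3. Models and the induction

The *model space* of $D$ is
$$\mathcal E=K(D)\oplus\mathcal E^\circ,\qquad \mathcal E^\circ=\bigoplus_{I\neq\emptyset}L^2((0,\infty)^I;K_I).$$
On the summand $I$ we put $t_j=0$ for $j\notin I$. Then $1_{t_i>0}\mathcal E=L^2((0,\infty);\mathcal E_i)$, where $\mathcal E_i$ is the model space of $D_i$. Dilations act unitarily by $U_Rv(t)=R^{-|I|/2}v(t/R)$.

The induction will supply inner products on the $K_I$ and uniformly bounded maps $j_L:K_I\to L^2(M_I)$ whose ranges are supported in $B_L$. If $D_I$ is nonresonant, the inner product is that of $L^2$ and $j_Lk=1_{B_L}k$. Define $J_L:\mathcal E\to L^2(M)$ on the summand $I$ by
$$J_Lv=1_{(L,\infty)^I}\,(1\otimes j_L)v.$$
Different summands have disjointly supported images. On $\{t_i>L\}$, $J_L$ is the identity tensored with the corresponding map for $D_i$. For $\rho\ge L$, it intertwines $\chi_\rho$, $\psi_{i,\rho}$, and Clifford multiplication by their differentials. On $\mathcal E^\circ$ it also intertwines all functions of $|t|_\infty$.

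A *symmetry* is a product-type unitary bundle endomorphism $g$ with $gD=\pm Dg$. For example, $c_i$ is a symmetry of $D_i$, and a grading is a symmetry.

**Definition.** $D$ is *tame* if it has (W), $\dim K(D)<\infty$, and there is a system $\mathcal D$ on $\mathcal E$ with the following properties.

* $\mathcal D$ has (W), satisfies $U_R\mathcal DU_R^*=R\mathcal D$, and has the models $\mathcal D_i$ of the $D_i$ as its face operators.
* Each symmetry acts unitarily on $\mathcal E$, commutes with $J_L$, and satisfies $g\mathcal D=\pm\mathcal Dg$ with the same sign as for $D$.
* Let $R$ be large, $L=R/\log R$, $h=L/R$ and $J=J_L$. Put $\omega(u,v)=\langle Du,Jv\rangle-\langle u,J\mathcal Dv\rangle$. Then for $u\in\operatorname{dom}D$ and $v\in\operatorname{dom}\mathcal D$,

$$\|u-JJ^*u\|\le Ch^\epsilon\|u\|_R,\tag{T1}$$
$$\|v-J^*Jv\|\le Ch^\epsilon\|v\|_R,\tag{T2}$$
$$R\,|\omega(u,v)|\le Ch^\epsilon\|u\|_R\|v\|_R.\tag{T3}$$

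$D$ is *strongly tame* if it is also nonresonant and (T1)–(T3) hold uniformly for $R^{1/2}\le L\le R$.

**Proposition 2.** *If $D_I$ is tame for all $I\ne\emptyset$, then $D$ has (W) and satisfies the conclusions of Theorem A.*

**Proposition 3.** *If $D_I$ is strongly tame for all $I\ne\emptyset$, then $D$ is tame. If $D$ is also nonresonant, it is strongly tame.*

These propositions imply Theorem A. On a closed manifold, $D$ is strongly tame with $\mathcal E=\ker D$ and $\mathcal D=0$. Under (NR), descending induction with Proposition 3 shows that $D_I$ is strongly tame for $|I|\ge2$. The same proposition then shows that each $D_i$ is tame, so Proposition 2 applies.

Sections 4–6 prove Proposition 2, and its hypothesis is assumed there. Section 7 proves Proposition 3.

## 4. The cone at infinity

### 4.1 The operator away from the origin

On vectors supported in $\{t_i,t_j\ge\delta\}$, the operators $c_i\partial_i+\mathcal D_i$ and $c_j\partial_j+\mathcal D_j$ agree, domains included. Indeed, by (P2) and (3), both equal $c_i\partial_i+c_j\partial_j+\mathcal D_{ij}$. They therefore glue to an operator $\mathcal D$ on $\{r>0\}$.

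Let $\mathcal C$ consist of the vectors that lie locally in these domains, and let $\mathcal C_c$ consist of those with compact support in $\{r>0\}$. Self-adjointness of the product operators and a partition of unity give the following regularity property.

**(Reg)** If $v,g$ are locally $L^2$ and $\langle v,\mathcal Dv'\rangle=\langle g,v'\rangle$ for all $v'\in\mathcal C_c$, then $v\in\mathcal C$ and $\mathcal Dv=g$.

Until §7.2, $J$ is defined only on $\mathcal E^\circ$.

**Lemma 4.** *Let $4L\le\rho\le R$, $u\in\operatorname{dom}D$, and $v\in\mathcal C$ with $\|v\|_R<\infty$. With an additional factor $(R/\rho)^2$ on the right,*

* *(T1) holds if $u$ vanishes on $B_\rho$;*
* *(T2) holds if $v$ vanishes on $B_\rho$;*
* *(T3) holds if either vanishes on $B_\rho$.*

*If the $D_i$ are strongly tame, this holds for all $L\ge R^{1/2}$.*

*Proof.* For vectors supported in $\{t_i\ge L\}$, apply the estimates for $D_i$ at each $t_i$, integrate, and use (3). The terms $c_i\partial_i$ cancel in $\omega$, because $c_i$ commutes with the identification map of $D_i$.

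In general, decompose the vector that vanishes on $B_\rho$ using the $\psi_{i,\rho/2}$. In (T3), multiply the other vector by $1-\chi(4t_i/\rho)$, which does not change the $i$-th term. Each cutoff increases the graph norm by a factor at most $CR/\rho$. ∎

By inserting further cutoffs $\chi_{\rho'}-\chi_{\rho''}$, we may use Lemma 4 on an annulus, with norms taken over a slightly larger annulus.

### 4.2 Separation of variables

Multiplication by $r^{(|I|-1)/2}$ on each summand identifies $\mathcal E^\circ$ with $L^2((0,\infty),dr;\mathcal L)$. Put $\Gamma=\sum_it_ic_i$ and $\gamma=\Gamma/r$. Then $\gamma$ is a unitary on $\mathcal L$ with $\gamma^2=-1$.

**Lemma 5.** *There is a self-adjoint operator $A$ on $\mathcal L$ with compact resolvent such that*
$$A\gamma=-\gamma A,\qquad \mathcal D=\gamma(\partial_r-A/r).$$
*More precisely, let $(e_k)$ be an orthonormal eigenbasis with eigenvalues $\lambda_k$. A locally $L^2$ vector $v=\sum v_k(r)e_k$ lies in $\mathcal C$ exactly when $\gamma\sum(v_k'-\lambda_kv_k/r)e_k$ is locally $L^2$, and this vector is then $\mathcal Dv$.*

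*Proof.* Let $v\in\mathcal C_c$. Choose smooth $\phi_n(t_i)$ vanishing near $0$, with $\phi_n\to t_i$ uniformly and $\phi_n'\to1_{t_i>0}$ boundedly. Then $\phi_nv$ converges in graph norm. By (3), $\partial_i(\phi_nv)$ and $\mathcal D_i\phi_nv$ converge separately, so $c_i\phi_nv$ also converges in graph norm. Moreover,
$$\mathcal Dc_i\phi_nv+c_i\phi_n\mathcal Dv=-2\partial_i(\phi_nv)+\phi_n'v.$$
Pass to the limit using (Reg), and sum over $i$. We find that $\Gamma$ preserves $\mathcal C_c$, that $\partial_r$ is locally bounded by the graph norm, and that
$$\mathcal D\Gamma+\Gamma\mathcal D=-(2r\partial_r+1).\tag{5}$$

Put $\hat A=\Gamma\mathcal D+r\partial_r$, so that $\mathcal D=\gamma(\partial_r-\hat A/r)$. The operator $\hat A$ commutes with dilations and with functions of $r$. By (5), it is symmetric and anticommutes with $\gamma$.

Let $\operatorname{dom}A$ be the set of $e\in\mathcal L$ for which the constant function $1\otimes e$ lies in $\mathcal C$. Dilation invariance gives $\hat A(1\otimes e)=1\otimes Ae$, which defines a symmetric operator $A$ anticommuting with $\gamma$.

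For $v\in\mathcal C_c$, the constant function with value $\int v\,dr$ equals $\int_0^\infty(rv)(s\,\cdot)\,ds/s$. Locally this integral converges in graph norm. Hence
$$\int v\,dr\in\operatorname{dom}A,\qquad A\int v\,dr=\int\hat Av\,dr.$$
In particular $A$ is densely defined. For $e\in\operatorname{dom}A^*$ we get
$$\langle\mathcal Dv,1\otimes e\rangle=\Big\langle A\int\gamma v\,\frac{dr}r,\,e\Big\rangle=\langle v,-r^{-1}\gamma A^*e\rangle.$$
By (Reg), $e\in\operatorname{dom}A$. Thus $A$ is self-adjoint.

To see that the resolvent is compact, apply Lemma 1(a) and a partition of unity to $g(r)e$, for a fixed nonzero $g\in C_c^\infty(0,\infty)$. The description of $\mathcal C$ follows in one direction by testing against $g(r)\gamma e_k$. In the other direction it follows from partial sums and (Reg). ∎

Every symmetry commutes with $A$. Let $E_\lambda=\ker(A-\lambda)$. For $e\in E_\lambda$, the vector $r^\lambda e$ is annihilated by $\mathcal D$. For $e'\in E_\mu$,
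$$\langle c(d\chi_\rho)r^\lambda e,r^\mu e'\rangle=-\langle\gamma e,e'\rangle.\tag{6}$$
Indeed, symmetry of $\mathcal D$ lets us replace $\chi_\rho$ by a radial cutoff, and $\langle\gamma e,e'\rangle=0$ unless $\mu=-\lambda$.

### 4.3 Inverses and extensions

Let $a\notin\operatorname{spec}A$. The Fourier transform in $\log r$ shows that
$$\mathcal D:\{v\in\mathcal C\cap r^{a+1/2}L^2:\mathcal Dv\in r^{a-1/2}L^2\}\longrightarrow r^{a-1/2}L^2$$
is an isomorphism. For $e\in E_\lambda$, its inverse is given by
$$\mathcal G_a(g\,\gamma e)=\begin{cases}r^\lambda e\int_0^rs^{-\lambda}g(s)\,ds,&\lambda<a,\\[2pt]-r^\lambda e\int_r^\infty s^{-\lambda}g(s)\,ds,&\lambda>a.\end{cases}\tag{7}$$

Fix $0<\kappa<\frac14$ such that every eigenvalue in $(-\frac12,\frac12)$ satisfies $|\lambda|\le\frac12-2\kappa$. Put $a_0=\frac12-\kappa$.

Let $v\in\mathcal C$ with $\|v\|_R\le1$, and put $w=\mathcal G_{a_0}\mathcal D(\chi_Rv)$. Then $\|r^{\kappa-1}w\|\le CR^{\kappa-1}$. The vector $\chi_Rv-w$ is annihilated by $\mathcal D$. It is $L^2$ near zero and lies in $r^{1-\kappa}L^2$ near infinity. Therefore, on $B_R$ and for $0<\theta\le1$,
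$$v=\sum_{|\lambda|<1/2}r^\lambda e_\lambda(v)+w,\qquad R^{\lambda+1/2}|e_\lambda(v)|\le C,\qquad \|w\|_{B_{\theta R}}\le C\theta^{1-\kappa}.\tag{8}$$
In particular,
$$\|v\|_{B_{\theta R}}\le C\theta^{2\kappa}.\tag{9}$$

Put $e(v)=\sum e_\lambda(v)$. This maps the maximal domain onto $V=\bigoplus_{|\lambda|<1/2}E_\lambda$. By (6) and (8),
$$\langle\mathcal Dv,v'\rangle-\langle v,\mathcal Dv'\rangle=\lim_{\rho\to0}\langle c(d\chi_\rho)v,v'\rangle=-\langle\gamma e(v),e(v')\rangle.$$

Suppose $\Lambda=\bigoplus\Lambda_\lambda$ with $\Lambda_\lambda\subset E_\lambda$ is *Lagrangian*, meaning that $\gamma\Lambda=V\ominus\Lambda$. The condition $e(v)\in\Lambda$ then defines a self-adjoint, dilation-covariant operator $\mathcal D_\Lambda$ on $\mathcal E^\circ$. It is a system, because $e(\phi v)=\phi(0)e(v)$. It has (W) by (9) and Lemma 1(b).

## 5. The Fredholm property

Fix $a\notin\operatorname{spec}A$. The spectrum is symmetric, so also $-a\notin\operatorname{spec}A$.

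Let $u\in\operatorname{dom}D$ be supported in $\{R\le r\le\mu^2R\}$, where $\mu>1$. Put
$$q=J^*u,\qquad m=\|r^{-a-1/2}q\|,\qquad v=\mathcal G_{-a}(r^{-2a-1}q).$$
Then $\|r^{a-1/2}v\|\le Cm$. By Lemma 4,
$$m^2=\langle Du,Jv\rangle-\omega(u,v)\le\big(C\|Du\|_{Y_a}+C_\mu h^\epsilon\|u\|_{W_a}\big)m$$
and
$$\|r^{-a-1/2}u\|\le Cm+C_\mu h^\epsilon\|u\|_{W_a}.$$
Here $C$ is independent of $\mu$, because $J$ intertwines functions of $|t|_\infty$. Hence, for $R\ge R(\mu)$,
$$\|u\|_{W_a}\le C\|Du\|_{Y_a}.\tag{10}$$

Choose $\zeta\in C_c^\infty(0,2)$ with $\sum_k\zeta(x-k)^2=1$, and put $\zeta_k=\zeta(\log r/\log\mu-k)$. Then $|d\zeta_k|\le C/(r\log\mu)$. Apply (10) to $\zeta_ku$ and sum the squares. For a large fixed $\mu$, the commutator terms are absorbed. So (10) holds for all compactly supported $u$ that vanish on a fixed large box.

Compactly supported elements are dense in $W_a$. Thus, for some $\rho$,
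$$\|u\|_{W_a}\le C\big(\|Du\|_{Y_a}+\|u\|_{B_\rho}\big)\qquad(u\in W_a).$$
By interior ellipticity and Rellich's theorem, $D_a$ has finite-dimensional kernel and closed range. The annihilator of its range is $\mathcal N_{-a}$. Therefore $D_a$ is Fredholm, and
$$\operatorname{ind}D_a=\dim\mathcal N_a-\dim\mathcal N_{-a}.\tag{11}$$

Now let $\|u\|_R\le1$, and apply the closed range estimate at $a_0$ to $\chi_Ru$. We obtain a decomposition, linear in $u$,
$$\chi_Ru=n+w,\qquad n\in\mathcal N_{a_0},\qquad \|n\|_{B_{2R}}\le C,\qquad \|w\|_{B_{\theta R}}\le C\theta^{1-\kappa}\tag{12}$$
for $R^{-1}\le\theta\le2$.

This verifies the hypothesis of Lemma 1(b) when $\theta R\ge1$, since $\mathcal N_{a_0}$ is finite dimensional. When $\theta R<1$, the hypothesis follows from the Sobolev embedding on $B_2$. Hence $D$ has (W).

## 6. The index

Assume $D$ is graded. Let $f$ be even with $\hat f\in C_c^\infty(-\tau,\tau)$. Put
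$$\sigma=4(\tau+1),\qquad \phi=\chi_{\sigma R},\qquad F=f(RD).$$
By Lemma 1(c), $\operatorname{Str}F=\operatorname{Str}(\phi F)$. Let $\mathcal D'=\mathcal D_\Lambda$ for the graded Lagrangian
$$\Lambda=E_0^-\oplus\bigoplus_{0<\lambda<1/2}E_\lambda.$$

### 6.1 A trace identity

Choose a bounded operator $G:Y_a^-\to W_a^+$ with $GD^+=1-\Pi^+$ and $D^+G=1-\Pi^-$, where
$$\Pi^+=\sum_k\langle\cdot,\alpha_k\rangle n_k,\qquad \Pi^-=\sum_k\langle\cdot,m_k\rangle\beta_k.$$
Here $(n_k)$ and $(m_k)$ are bases of $\mathcal N_a^+$ and $\mathcal N_{-a}^-$, and $(\alpha_k)$ and $(\beta_k)$ are compactly supported dual families.

By finite propagation, $F$ acts as $f(0)$ on every solution of $Dn=0$. So for large $R$,
$$\operatorname{Tr}(\phi F\Pi^+)-\operatorname{Tr}(\phi F\Pi^-)=f(0)\operatorname{ind}D_a^+.$$
The operators $\phi F$ and $D\phi F$ are trace class and compactly supported on both sides. Thus $\phi F$ is trace class on $W_a$, and $\operatorname{Tr}(\phi FGD^+)=\operatorname{Tr}(D^+\phi FG)$. Expanding both sides gives
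$$\operatorname{Str}f(RD)=f(0)\operatorname{ind}D_a^++\operatorname{Tr}(c(d\phi)FG).\tag{13}$$

### 6.2 The limit of the last term

**Lemma 6.** *As $R\to\infty$, the last term of (13) converges to*
$$\xi_a(f):=\operatorname{Tr}\big(c(d\chi_\sigma)f(\mathcal D')\mathcal G_a\big),$$
*where the trace is over odd vectors.*

*Proof.* Write $T_R=Rc(d\phi)F$ and $\mathcal T=c(d\chi_\sigma)f(\mathcal D')$.

*Step 1: convergence of $T_R$.* For $g$ with $\hat g\in C_c^\infty(-\tau,\tau)$, put $\delta(g)=g(RD)J-Jg(R\mathcal D')$. Let $u\in\operatorname{dom}D$, and let $v\in\operatorname{dom}\mathcal D'$ vanish on $B_{(\tau+1)R}$. The derivative in $s$ of
$$\langle e^{\mathrm isRD}u,Je^{\mathrm isR\mathcal D'}v\rangle$$
is $\mathrm iR\omega$ evaluated on the evolved vectors. For $|s|\le\tau$, the second evolved vector vanishes on $B_R$. Lemma 4 therefore gives
$$|\langle u,\delta(g)v\rangle|\le o(1)\|u\|_R\|v\|_R.$$

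We remove the graph norms using two identities of forms, in which $DJ-J\mathcal D'$ stands for $\omega$:
$$(RD+\mathrm i)\delta(g)=\delta((x+\mathrm i)g)-R(DJ-J\mathcal D')g(R\mathcal D'),$$
$$\delta(g)(R\mathcal D'+\mathrm i)=\delta((x+\mathrm i)g)-g(RD)R(DJ-J\mathcal D').$$
The first gives $\|\delta(g)v\|\le o(1)\|v\|_R$ for every such $g$. The second then gives $\|\delta(f)(R\mathcal D'+\mathrm i)v\|\le o(1)\|v\|_R$.

For arbitrary $v\in\operatorname{dom}\mathcal D'$, the vector $c(d\phi)\delta(f)(R\mathcal D'+\mathrm i)v$ is unchanged if we replace $v$ by $(1-\chi_{(\tau+1)R})v$. Hence $\|Rc(d\phi)\delta(f)\|\to0$. Also $\|T_R(1-JJ^*)\|\to0$, by Lemma 4 applied to the range of $T_R^*$. Thus
$$T_R-JU_R\mathcal TU_R^*J^*\longrightarrow0\tag{14}$$
in operator norm. Both terms are bounded in $\mathcal S_{1/2}$ by Lemma 1(c), so (14) also holds in trace norm.

*Step 2: convergence of $G$.* Let $g\in\mathcal E^\circ$ be odd and compactly supported in $\{r>0\}$. Put
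$$u_R=R^{-1}GJU_Rg,\qquad q_R=U_R^*J^*u_R.$$
Since $G$ is bounded, $q_R$ is bounded in $r^{a+1/2}L^2$. Outside a fixed compact set, $RDu_R=JU_Rg$. For $v\in\mathcal C_c$, Lemma 4 gives
$$\langle q_R,\mathcal Dv\rangle=\langle JU_Rg,JU_Rv\rangle+o(1)=\langle g,v\rangle+o(1).$$
By (Reg), every weak limit point of $q_R$ equals $\mathcal G_ag$. So $R^{-1}U_R^*J^*GJU_R$, compressed to any fixed annulus, is uniformly bounded and converges weakly to the compression of $\mathcal G_a$.

Pair this with the fixed trace class operator $\mathcal T$, which is supported in an annulus, and use (14). ∎

### 6.3 Evaluation on the cone

Choose $0<b<a_0$ smaller than every positive eigenvalue of $A$. Define $W_b$ and $Y_b$ for $\mathcal D'$ as for $D$, imposing $e(v)\in\Lambda$ at the origin. By (7) and (8), $(\mathcal D')^+:W_b^+\to Y_b^-$ is invertible with inverse $\mathcal G_b$. The proof of (13) therefore gives
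$$\xi_b(f)=\operatorname{Str}f(\mathcal D').$$

By dilation covariance, the tempered distribution $f\mapsto\operatorname{Str}f(\mathcal D')$ annihilates $xf'(x)$. Every even Schwartz function vanishing at zero has this form. Hence
$$\xi_b(f)=f(0)\operatorname{Str}e^{-\mathcal D'^2}.$$

Let $e\in E_\lambda^+$. On the modes $e$ and $\gamma e$, the operator $\mathcal D'^2$ is a Bessel operator
$$L_\nu=-\partial_r^2+(\nu^2-\tfrac14)r^{-2}$$
with boundary behaviour $r^{\nu+1/2}$. By the choice of $\Lambda$, the two orders are
$$\big(|\lambda|-\tfrac12,\ |\lambda|+\tfrac12\big)\ \text{ if }\lambda>0,\qquad \big(|\lambda|+\tfrac12,\ |\lambda|-\tfrac12\big)\ \text{ if }\lambda\le0.$$
For $\nu>-1$ we use the classical formulas (see [Ch, Wa])
$$e^{-L_\nu}(r,r)=\tfrac r2e^{-r^2/2}I_\nu(r^2/2),\qquad \int_0^\infty e^{-x\cosh\beta}I_\nu(x)\,dx=\frac{e^{-\nu\beta}}{\sinh\beta}.$$
With $\cosh\beta=1+2\alpha$, they give $\operatorname{Tr}(e^{-\alpha r^2}e^{-L_\nu})=e^{-\nu\beta}/(2\sinh\beta)$. The operator $e^{-\alpha r^2}e^{-\mathcal D'^2}$ is trace class by Lemma 1(c), so we may sum over the modes:
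$$\operatorname{Str}\big(e^{-\alpha r^2}e^{-\mathcal D'^2}\big)=\frac1{2\cosh(\beta/2)}\sum_{\lambda\in\operatorname{spec}A^+}\operatorname{sgn}(\lambda-b)e^{-\beta|\lambda|}.$$
By (4), the left side tends to $\operatorname{Str}e^{-\mathcal D'^2}$ as $\alpha\downarrow0$. Thus $\eta_b(A^+)$ exists and $\xi_b(f)=\frac12f(0)\eta_b(A^+)$.

When $a$ increases past $\lambda$, each vector $e$ in an orthonormal basis of $E_\lambda^+$ adds $\langle\cdot,r^{-\lambda}\gamma e\rangle r^\lambda e$ to $\mathcal G_a$, by (7). By (6), this changes $\xi_a(f)$ by $-f(0)$. It changes $\eta_a(A^+)$ by $-2$. Therefore $\xi_a(f)=\frac12f(0)\eta_a(A^+)$ for all $a\notin\operatorname{spec}A$, and
$$\lim_{R\to\infty}\operatorname{Str}f(RD)=f(0)\big(\operatorname{ind}D_a^++\tfrac12\eta_a(A^+)\big).$$
Equicontinuity extends this to all even Schwartz functions. Taking $f(x)=e^{-x^2}$ proves (2).

For ungraded $D$, apply (2) to $\begin{pmatrix}0&D\\D&0\end{pmatrix}$. Its heat supertrace vanishes, so $\operatorname{ind}D_a=-\frac12\eta_a(A)$. In particular,
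$$\operatorname{ind}D_{\lambda+\delta}-\operatorname{ind}D_{\lambda-\delta}=\dim E_\lambda\qquad\text{for small }\delta>0.\tag{15}$$
The family $\langle r\rangle^{-a}D\langle r\rangle^a:W_0\to Y_0$ is norm continuous. So (15) shows that $D_a$ is not Fredholm for $a\in\operatorname{spec}A$. This proves Proposition 2. ∎

## 7. Proof of Proposition 3

Assume that all $D_I$ with $I\neq\emptyset$ are strongly tame. The spaces $\mathcal N_a$ increase with $a$. By (11) and constancy of the index, they are constant between eigenvalues. Write $\mathcal N_{\lambda\pm}=\mathcal N_{\lambda\pm\delta}$ for small $\delta>0$.

### 7.1 Leading terms of solutions

**Lemma 7.** *For each $\lambda\in\mathbb R$ there is a linear map $\ell_\lambda:\mathcal N_{\lambda+}\to E_\lambda$, with kernel $\mathcal N_{\lambda-}$, such that*
$$\|n-J_L(r^\lambda\ell_\lambda n)\|_{\Omega_\rho}\le C\rho^{\lambda+1/2}(L/\rho)^\epsilon|n|\qquad(\rho^{1/2}\le L\le\rho).\tag{16}$$
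*Here $|n|$ is any fixed norm on $\mathcal N_{\lambda+}$.*

*Proof.* Let $p_L$ multiply the summand $I$ by $1_{(L,\infty)^I}$. By (T2) for $D_I$, unit vectors in $K_I$ have norm $O(L^{-\epsilon})$ outside $B_L$. Hence $J_L^*J_{L'}=p_{L'}+O(L^{-\epsilon})$ on $\mathcal E^\circ$ for $L\le L'$. Also $p_{L'}J_{L'}^*=J_{L'}^*$. With Lemma 4 this gives, for $Dn=0$ and $C^{-1}\rho^{1/2}\le L\le L'\le\rho$,
$$\|n-J_{L'}J_{L'}^*n\|_{\Omega_\rho}+\|J_L^*n-J_{L'}^*n\|_{\Omega_\rho}\le C(L'/\rho)^\epsilon\|n\|_{\Omega'_\rho},\tag{17}$$
where $\Omega'_\rho$ is a larger annulus of comparable radii.

Let $n\in\mathcal N_{\lambda+}$. Put $\phi_k=\chi_{2^{k+1}}-\chi_{2^k}$ and, for a large $k_0$,
$$q=\sum_{k\ge k_0}\phi_kJ^*_{2^{k/2}}n.$$
By (17), we may replace $q$ on $\operatorname{supp}\phi_k$ by $J^*_{2^{k/2}}n$, with a power saving. Lemma 4 then gives, for $v\in\mathcal C_c$ and some $\delta>0$,
$$|\langle q,\mathcal D(\phi_kv)\rangle|\le C2^{-k(1+2\delta)}\|n\|_{\Omega'_{2^k}}\|\phi_kv\|_{2^k}.$$
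Decrease $\delta$ so that $4\delta$ is at most the exponent in (17), and so that $[\lambda-\delta,\lambda+\delta]$ contains no eigenvalue other than possibly $\lambda$. Put $a=\lambda-\delta$. Sum over $k$, using $n\in\mathcal N_{\lambda+\delta}$ and the boundedness of $\mathcal G_{-a}$:
$$|\langle q,\mathcal Dv\rangle|\le C|n|\big(\|r^{a-1/2}v\|+\|r^{a+1/2}\mathcal Dv\|\big)\le C|n|\,\|r^{a+1/2}\mathcal Dv\|.$$

By the Riesz theorem and (Reg), there is $w\in r^{a+1/2}L^2$ with $\mathcal D(q-w)=0$. The behaviour of $q-w$ at zero excludes exponents below $\lambda-\delta$. Its behaviour at infinity excludes those above $\lambda+\delta$. Hence $q=r^\lambda e+w$ with $e\in E_\lambda$. Define $\ell_\lambda n=e$.

Using (17) with $L,L'$ comparable to $\rho^{1/2}$, we first get $\|n\|_{\Omega_\rho}\le C\rho^{\lambda+1/2}|n|$. Using it again gives (16). By (16) and Lemma 4,
$$\|n\|^2_{\Omega_\rho}=\|r^\lambda\ell_\lambda n\|^2_{\Omega_\rho}+O(\rho^{2\lambda+1-\epsilon})|n|^2.\tag{18}$$
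This identifies the kernel of $\ell_\lambda$. ∎

### 7.2 Definition of the model

Put $\Lambda_\lambda=\operatorname{im}\ell_\lambda$. By (11) and (15),
$$\dim\Lambda_\lambda+\dim\Lambda_{-\lambda}=\dim E_\lambda.$$
For $n\in\mathcal N_{\lambda+}$ and $n'\in\mathcal N_{(-\lambda)+}$, we have $0=\langle D(\chi_\rho n),n'\rangle=\langle c(d\chi_\rho)n,n'\rangle$. By (16), Lemma 4 and (6), this tends to $-\langle\gamma\ell_\lambda n,\ell_{-\lambda}n'\rangle$ as $\rho\to\infty$. Therefore $\Lambda=\bigoplus_{|\lambda|<1/2}\Lambda_\lambda$ is Lagrangian. Define
$$\mathcal D=0\oplus\mathcal D_\Lambda\quad\text{on }K(D)\oplus\mathcal E^\circ.$$

We have $K(D)=\mathcal N_{(-1/2)+}$. By (18), its $L^2$ subspace is $K^0=\mathcal N_{(-1/2)-}$, and
$$\|k\|^2_{B_L}=|\ell_{-1/2}k|^2\log L+O(|k|^2).$$
Elements of $K^0$ have extra polynomial decay, so the $L^2$ pairing of $K^0$ with $K(D)$ converges. Let $K^1$ be the annihilator of $K^0$ in $K(D)$. For $k=k^0+k^1\in K^0\oplus K^1$, set
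$$|k|^2=\|k^0\|^2+|\ell_{-1/2}k^1|^2,\qquad \hat k=k^0+\frac{k^1}{\sqrt{\log L}},\qquad j_Lk=1_{B_L}\hat k.$$
All these constructions respect symmetries.

From now on take $L=R/\log R$ if $K^1\ne0$, and any $L\in[R^{1/2},R]$ if $K^1=0$. In both cases,
$$j_L^*j_L=1+O(h^\epsilon),\qquad \|\hat k\|_{B_{2R}\setminus B_L}\le Ch^\epsilon|k|.\tag{19}$$
For $k^0$ this uses $L^{-1}\le h$. For $k^1$ it uses $\log(2R/L)/\log L=O(h^{1/2})$.

### 7.3 Proof of (T1)–(T3)

We may assume that $h$ is small and that $\|u\|_R,\|v\|_R\le1$. Put $\rho=\theta R$, where $4h\le\theta\le\frac14$. Call a quantity *small* if it is $O(\theta^\kappa+\theta^{-C}h^\epsilon)$. It suffices to show that the left sides of (T1)–(T3) are small. We can then take $\theta$ to be a sufficiently small positive power of $h$.

**Decomposition of $u$.** Fix a complement of $\mathcal N_{\lambda-}$ in $\mathcal N_{\lambda+}$ for each eigenvalue $|\lambda|<\frac12$. Write the solution in (12) accordingly as
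$$n=\hat k+\sum_{|\lambda|<1/2}n_\lambda,\qquad k\in K(D).$$
We claim that $m:=|k|+\sum R^{\lambda+1/2}|n_\lambda|$ is bounded.

On $\Omega_R$, the norm of $\hat k$ is $o(m)$ as $R\to\infty$. Apply (16) and Lemma 4 there with parameter $R^{1/2}$. Distinct powers of $r$ are linearly independent on an annulus, so
$$\sum R^{\lambda+1/2}|n_\lambda|\le C+o(m).$$
The bound on $\|n\|_{B_L}$ and (19) then give $|k|\le C+o(m)$. Hence $m\le C$. It follows that
$$\|u-\hat k\|_{B_{2\rho}}\le C\theta^{2\kappa},\qquad \|u-j_Lk\|_{B_{2\rho}}\le C(\theta^{2\kappa}+h^\epsilon).\tag{20}$$

**(T1).** Apply Lemma 4 to $(1-\chi_\rho)u$. By (20), $\chi_\rho u-j_Lk$ is small. By (19), $(1-JJ^*)j_Lk$ is small.

**(T2).** On $K(D)$ this is (19). For $v\in\mathcal E^\circ$, apply (9) to $\chi_\rho v$ and Lemma 4 to $(1-\chi_\rho)v$.

**(T3).** For $v\in K(D)$, (19) gives
$$R\omega(u,v)=R\langle Du,\chi_R\hat v\rangle+O(h^\epsilon)=R\langle u,c(d\chi_R)\hat v\rangle+O(h^\epsilon)=O(h^\epsilon).$$

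Now let $v\in\operatorname{dom}\mathcal D_\Lambda$. By Lemma 4, $R\omega((1-\chi_\rho)u,v)$ is small. What remains is
$$R\omega(\chi_\rho u,v)=R\langle\chi_\rho Du,Jv\rangle-R\langle\chi_\rho u,J\mathcal Dv\rangle+R\langle c(d\chi_\rho)u,Jv\rangle.$$
The first term is small by (9). The second is small by (20), because $J\mathcal Dv$ vanishes on $B_L$.

In the third term, $Rc(d\chi_\rho)$ is supported in $\Omega_\rho$ and has norm $O(\theta^{-1})$. Insert the decompositions (12) of $u$ and (8) of $v$.

* The contribution of $\hat k$ is small by (19).
* The other terms that contain a remainder $w$ are $O(\theta^{-1}\theta^{1-\kappa}\theta^{2\kappa})=O(\theta^\kappa)$.
* By (16) and Lemma 4, the rest differs by a small quantity from
$$R\sum_{\lambda,\mu}\big\langle c(d\chi_\rho)r^\lambda\ell_\lambda n_\lambda,\;r^\mu e_\mu(v)\big\rangle.$$

The last sum vanishes by (6), since both $\ell_\lambda n_\lambda$ and $e_\mu(v)$ lie in the Lagrangian $\Lambda$. This proves Proposition 3, and with it Theorem A. ∎

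## 8. Theorems B and C, and depth two

### 8.1 Proof of Theorem B

The manifolds $M_I$ have bounded geometry. At a point with $t_j\ge1$, the diagonal heat kernel and its derivatives differ from those of the product operator by $O(e^{-ct_j^2/s})$, uniformly for bounded $s>0$ [CGT].

The product operator has zero pointwise heat supertrace, by the symmetry used in Lemma 1(c). The local index theorem [BGV, Ch. 4] states that the pointwise heat supertrace converges locally uniformly to the top-degree part of $\mathrm{AS}(D)$ as $s\downarrow0$. Hence
$$\lim_{s\downarrow0}\operatorname{Str}e^{-sD^2}=\int_X\mathrm{AS}(D).$$

On the $j$-th end of $M_i$ we have $D_i^\partial=c_ic_j\partial_j+c_iD_{ij}$. In the product model, the first term contributes nothing to $\operatorname{tr}(D_i^\partial e^{-s(D_i^\partial)^2})(y,y)$, because the Gaussian is even. The second contributes nothing, because it anticommutes with the even unitary $c_ic_j$, which commutes with the heat operator. So the inner integrals in $\eta_\partial$ converge absolutely.

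Cyclicity of the supertrace gives
$$\frac d{ds}\operatorname{Str}(\chi_\rho e^{-sD^2})=\tfrac12\operatorname{Str}\big(c(d\chi_\rho)De^{-sD^2}\big).$$
In the term containing $\partial_i\chi_\rho$, replace the heat kernel by that of the $i$-th product. The pointwise supertrace of $c_iDe^{-sD^2}$ becomes
$$2(4\pi s)^{-1/2}\operatorname{tr}\big(D_i^\partial e^{-s(D_i^\partial)^2}\big)(y,y).$$
Integrate in $t_i$ and let $\rho\to\infty$. Locally uniformly in $s$, we obtain
$$\frac d{ds}\operatorname{Str}e^{-sD^2}=-\frac1{2\sqrt{\pi s}}\sum_i\int_{M_i}\operatorname{tr}\big(D_i^\partial e^{-s(D_i^\partial)^2}\big)(y,y)\,dy.$$
Now integrate over $(0,\infty)$ and use (2). ∎

### 8.2 Proof of Theorem C

Treat the sets $I$ with $|I|\ge2$ in order of decreasing size. Suppose $D_{I'}$ is already nonresonant for every $I'\supsetneq I$. By Theorem A, $K_I$ is finite dimensional.

For large $\rho$, the form $\langle\chi_\rho k,k'\rangle$ is positive definite on $K_I$. Let $\Pi$ be the orthogonal projection onto $\chi_\rho K_I$, and put
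$$D_I'=(1-\Pi)D_I(1-\Pi)=D_I+Z.$$
The operator $Z$ is self-adjoint, has finite rank, and is supported in $B_{2\rho}$. It anticommutes with $c_i$ for $i\in I$, and with the grading. Since $\|D_I\chi_\rho k\|\le C\rho^{-1}\|k\|_{B_{2\rho}}$, we have
$$\|Z\|\le3\|D_I\Pi\|=O(\rho^{-1/2}).$$

Let $u\in K(D_I')$ and put $u'=(1-\Pi)u$. Then $D_Iu'\in\chi_\rho K_I$. For $k\in K_I$,
$$\langle D_Iu',k\rangle=\lim_{R\to\infty}\langle u',c(d\chi_R)k\rangle=0,$$
because the norms of $u'$ and $k$ on $B_R$ grow more slowly than every power of $R$. By positive definiteness, $D_Iu'=0$. So $u'$ lies in $K_I$ and is orthogonal to $\chi_\rho K_I$, which forces $u'=0$. Thus $K(D_I')=\chi_\rho K_I\subset L^2$.

Add $\prod_{i\in I}(1-\chi(t_i))\otimes Z$ to $D$, and replace each $t_j$ by $\max(t_j-2\rho,0)$. The resulting operator again satisfies the assumptions of §1.1, and the weighted spaces are unchanged. Only the face operators indexed by subsets of $I$ have changed. After finitely many steps (NR) holds, and the total perturbation is as small as desired. ∎

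### 8.3 The corner term in depth two

Let $X$ have depth two and let $D$ be graded. Then $K_{ij}=\ker D_{ij}$ on the closed corner. The Lagrangian of §7.2 for $D_i$ is the space $\Lambda_i\subset\bigoplus_jK_{ij}$ of limiting values of bounded solutions on $M_i$. For an ordered pair $(i,j)$ put
$$V_{ij}=\{x\in K_{ij}^+:c_ic_jx=-\mathrm ix\},\qquad\text{so that }K_{ij}^+=V_{ij}\oplus V_{ji}.$$
The operator $\bigoplus_jc_ic_j$ maps $\Lambda_i^+$ onto its orthogonal complement in $\bigoplus_jK_{ij}^+$. So $\Lambda_i^+$ is the graph of a unitary
$$S_i:\bigoplus_jV_{ji}\to\bigoplus_jV_{ij}.$$
Together these maps form a unitary $S$ on $\bigoplus_{i\ne j}V_{ij}$.

**Corollary D.** *Let $a\notin\operatorname{spec}A$. Write the eigenvalues of $S$, with multiplicity, as $e^{-\mathrm i\pi(\lambda_k-1/2)/2}$ with $a<\lambda_k<a+4$. Then*
$$\eta_a(A^+)=\sum_k\Big(1-\frac{\lambda_k}2\Big)-\operatorname{sgn}(a)\sum_i\dim\ker_{L^2}D_i^\partial.$$

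*Proof.* On the summands $K_i$ we have $A=0$. On the arc $(t_i,t_j)=(\cos\vartheta,\sin\vartheta)$, polar coordinates give $A=c_ic_j\partial_\vartheta+\frac12$. The endpoint values at the vertex $i$ must lie in $\Lambda_i$.

For an eigenfunction with eigenvalue $\lambda$, the $V_{ij}$-component is multiplied by $z=e^{\mathrm i\pi(\lambda-1/2)/2}$ along the arc from $i$ to $j$. The vertex conditions therefore read $y=zSy$. So the remaining spectrum of $A^+$ is the union of the progressions $\lambda_k+4\mathbb Z$. Summing the geometric series, each progression contributes $1-\lambda_k/2$. ∎

The integer $\dim V_{ij}-\dim V_{ji}$ is the index of the chiral corner operator. These corner indices are the source of the anomaly in [CL2], and they need not vanish here.

**Example.** Let $X$ be a square, so that $M=\mathbb R^2$. Twist the Dirac operator by a compactly supported magnetic field of flux $2\pi\Phi>0$. Each corner has index $\pm1$, so no smoothing perturbation is Fredholm on $L^2$. Here
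$$\int_X\mathrm{AS}(D)=\Phi,\qquad \eta_\partial=0,\qquad \operatorname{spec}A^+=\tfrac12-\Phi+\mathbb Z.$$
For $a$ just below $-\frac12$, Theorem B gives $\operatorname{ind}D_a^+=\lceil\Phi\rceil-1$. This agrees with the Aharonov–Casher count of $L^2$ zero modes [AC].
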